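# Long-range easy-axis antiferromagnetic order in three-dimensional optical lattices with weakly state-dependent tunneling

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a weak spin dependence of the hopping amplitudes, $t_{\uparrow,\downarrow}=t(1\pm\delta)$, leads to long-range easy-axis antiferromagnetic order at positive temperature in the half-filled Hubbard model on the simple cubic lattice. The result holds for every sufficiently small $\delta>0$, for $U/t\ge C\delta^{-2}$, and for $T\le\theta_0t^2/U$, with $C$ and $\theta_0$ independent of $\delta$. A single site-resolved image then shows macroscopic staggered magnetization with probability at least $1-\exp(-c\delta^{-2/5})$, however large the sample. We also prove that the easy axis gives the largest antiferromagnetic signal at every repulsive coupling, temperature and hopping imbalance.

## 1. Introduction

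Optical lattices with tunable state-dependent tunneling are available for fermionic atoms [1], and an antiferromagnetic (AFM) transition has been observed in a nearly homogeneous three-dimensional Hubbard system [2]. Sotnikov [3] proposed using a small hopping imbalance to align the order with the axis measured by a quantum gas microscope. His analysis rests on dynamical mean-field theory, with images sampled from local magnetizations. Quantum Monte Carlo results support the easy-axis picture [4].

Proofs of AFM order are known in two other regimes. One is the Falicov–Kimball limit and its neighborhood $t_\downarrow\ll t_\uparrow$, where the model is nearly classical [5–7]. The other is spin-independent hopping at strong coupling. There a recent preprint of Mishra and Senthilkumar [8] proves ground-state order in dimensions $d\ge2$ and positive-temperature order for $d\ge4$, leaving $d=3$ at $T>0$ open. The classical results for spin models [9,10] do not transfer directly, since a comparison of free energies [11] does not control order at zero field.

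Here we treat the regime proposed in Ref. [3]: $d=3$, $T>0$, and $t_\downarrow/t_\uparrow$ close to one. To our knowledge, this is the first proof of positive-temperature AFM order in the cubic-lattice Hubbard model away from the Falicov–Kimball regime.

Two recent ideas are essential. The first is the fermionic Lee–Yang theorem of Rayudu, Misawa, Zhao and Takahashi [12]. The second, from Ref. [8], is to isolate a box by two auxiliary polarizing fields and compare it with a Heisenberg magnet. The correlation inequality used for this purpose in Ref. [8] is derived for equal hopping amplitudes. We replace it by inequality (10) below, which holds in an anisotropic environment.

## 2. Theoretical description

Let $\Lambda$ be a cube of even side $L$ in the simple cubic lattice, with periodic or open boundaries. At chemical potential $U/2$ the Hamiltonian is, up to a constant,

$$
H=\sum_eK_e+\frac U2\sum_xD_x,\qquad K_e=-\sum_{\alpha=\uparrow,\downarrow}t_\alpha(c^\dagger_{x\alpha}c_{y\alpha}+{\rm h.c.}),\tag{1}
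$$

where $e=\langle xy\rangle$, $D_x=(n_x-1)^2$ and $t_{\uparrow,\downarrow}=t(1\pm\delta)$. The operator $P_x=1-D_x$ projects on single occupancy. Brackets denote the Gibbs state on the full Fock space at $\beta=1/T$.

We write $X_x,Y_x,Z_x$ for twice the spin operators, $\varepsilon_x=\pm1$ for the sublattice sign, and

$$
\sigma_x=\varepsilon_xZ_x,\qquad M=L^{-3}\sum_x\sigma_x .
$$

An *image* is a joint measurement of all $\sigma_x$. The Hamiltonian is invariant under rotations about $Z$. It is also invariant under the particle–hole map $c_{x\alpha}\to\varepsilon_xc^\dagger_{x\alpha}$, which sends $(X,Y,Z)$ to $(-X,Y,-Z)$.

For any Hamiltonian $H'$ and perturbation $V$, put

$$
\Phi(H')=\beta^{-1}\ln{\rm Tr}\,e^{-\beta H'},\qquad \Psi_{H'}(V)=\Phi(H'-V)-\Phi(H').
$$

The response $\Psi_{H'}$ is increasing and convex, so $\Psi_{H'}(V)\le\langle V\rangle_{H'-V}$.

We choose units with $t_\uparrow t_\downarrow/U=1$. In all estimates involving constants we assume $\delta\le1/2$, $\beta\ge2$ and $U$ large, so that $\|K_e\|\le C\sqrt U$. The positive constants $c,C$ may change from line to line but never depend on $\delta,U,\beta,L$.

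The superexchange operator of a bond is

$$
W_e=-\frac1U\sum_\alpha t_\alpha^2(n_{x\alpha}-n_{y\alpha})^2+\frac{t_\uparrow t_\downarrow}U(X_xX_y+Y_xY_y).
$$

It satisfies $P_xK_e^2P_x=-UW_eP_x$. On two singly occupied sites it is the XXZ coupling

$$
W_e=X_xX_y+Y_xY_y+(1+\kappa)(Z_xZ_y-1),\qquad \kappa=\frac{2\delta^2}{1-\delta^2}.\tag{2}
$$

We pass to spins only on a chosen set $R\subset\Lambda$. Let $H_R$ be obtained from $H$ by replacing $K_e$ with $W_e$ on every bond touching $R$, and restricting to $P_x=1$ for $x\in R$. The error is proportional to $|R|$ rather than to the volume.

**Lemma 1.** *Let $V$ be a real function of $\{\sigma_x\}_{x\in R}$, and let $v_x$ be its largest change when $\sigma_x$ alone is changed. There is a constant $v_0>0$ such that, if all $v_x\le v_0$,*

$$
\ln\langle e^V\rangle\le\Psi_{H_R}(V)+C\sum_xv_x^2+C|R|U^{-1/2}.\tag{3}
$$

*Proof.* For $0\le s\le1$, let $H^{(s)}$ be $H$ with $K_e$ replaced by $sK_e+(1-s^2)W_e$ on bonds touching $R$.

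*(i) Charge fluctuations.* Consider the Gibbs state of $H^{(s)}-V$, allowing also site-dependent interactions $U_x\in[U/2,U]$. Let $x$ maximize $\langle D_x\rangle$, and call the maximum $d$. Since $K_e$ has no matrix elements between singly occupied states, Cauchy–Schwarz gives $|\langle K_e\rangle|\le C\sqrt{Ud}$.

Replacing the state at $x$ by $P_x/2$ lowers the entropy by at most $\ln2$. The variational principle therefore gives $Ud/4\le C\sqrt{Ud}+C$, that is,

$$
\langle D_x\rangle\le C/U\quad\text{for all }x.\tag{4}
$$

Consequently, an operator $O$ on at most three sites whose compression to single occupancy vanishes obeys $|\langle O\rangle|\le C\|O\|U^{-1/2}$.

*(ii) Passage to spins.* Take $U_x=U$. For a bond $e$ touching $R$, put $K_e^+=K_eP_xP_y$. The identity $\langle[H^{(s)}-V,K_e^+]\rangle=0$ has the following contributions.

- The interaction gives $U\langle K_e^+\rangle$.
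- The hopping on $e$ gives $-sU\langle W_e\rangle+O(\sqrt U)$.
- The hopping on an adjacent bond gives $O(\sqrt U)$, because the commutator has zero compression to single occupancy.
- The exchange terms and $V$ give $O(\sqrt U)$ by their norms.

By (4), $\langle K_e\rangle=2\,{\rm Re}\langle K_e^+\rangle+O(U^{-1/2})$. Hence $\langle K_e-2sW_e\rangle=O(U^{-1/2})$ and

$$
|\partial_s\Phi(H^{(s)}-V)|\le C|R|U^{-1/2}.
$$

At $s=0$ the $D_x$ with $x\in R$ are conserved. A sector in which $j$ specified ones equal 1 has partition function at most $e^{-\beta(U/2-C)j}$ times that of $H_R-V$. This follows by deleting, in both sectors, the bounded terms touching these sites. Summing over sectors, and repeating the argument for $V=0$, we get

$$
|\Psi_H(V)-\Psi_{H_R}(V)|\le C|R|U^{-1/2}.
$$

*(iii) Passage to images.* The product $e^{-H}e^V$ is the ordered exponential of $A(s)=V-e^{-sV}He^{sV}$ over $0\le s\le1$. Hölder's inequality for Schatten norms and the bound $\|e^A\|_p\le\|e^{{\rm Re}A}\|_p$ [13] give

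$$
\ln\langle e^V\rangle\le\int_0^1\big[\Phi(-{\rm Re}A(s))-\Phi(H)\big]ds .
$$

Here $-{\rm Re}A(s)=H-V+\sum_eK_e'$. The matrix elements of $K'_e$ are those of $K_e$ times $\cosh(s\,\Delta V)-1$, where $|\Delta V|\le v_x+v_y$. Thus $\|K_e'\|\le C\sqrt U(v_x^2+v_y^2)$ and $P_xP_yK'_eP_xP_y=0$, so

$$
K_e'\ge-C(v_x^2+v_y^2)\,[1+U(D_x+D_y)].
$$

For small $v_0$, the $D$ terms lower the interactions to values in $[U/2,U]$. Convexity and (4) then bound the integrand by $\Psi_H(V)+C\sum v_x^2$. ∎

We call a Hamiltonian *mixed* if it arises from some $H_R$ by giving each bond inside $R$ its own real amplitudes $t_\alpha$, and adding a constant and real fields $\sum_{x\in R}g_xY_x$. This allows all XXZ couplings with $J_z\ge J_\perp\ge0$ inside $R$. The class contains (1), with $R=\emptyset$, and the Heisenberg model, with $R=\Lambda$. All its members are particle–hole symmetric.

Let $\nu_{x\alpha}\in\{0,1\}$ be the deviation of $n_{x\alpha}$ from the Néel configuration $\sigma\equiv1$. Then

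$$
\sigma_x=1-\nu_{x\uparrow}-\nu_{x\downarrow},\qquad D_x=(\nu_{x\uparrow}-\nu_{x\downarrow})^2 .
$$

An *elementary gate* is either $e^{-sD_x}$ with $s\ge0$, or the exponential of a real combination of hopping terms and operators $X_x,Y_x$. A *gate* is a limit of positive multiples of products of elementary gates. We need the following form of the theorem of Ref. [12].

**Lemma 2.** *For gates $G_1,\dots,G_m$, the polynomial*

$$
F(u)={\rm Tr}\prod_{j=1}^m\Big(G_j\prod_{x,\alpha}u_{jx\alpha}^{\nu_{x\alpha}}\Big)\tag{5}
$$

*either vanishes identically or has no zeros with all $|u_{jx\alpha}|<1$. The same holds after some variables are set to 1. For a mixed $H'$ and $\tau>0$, the operator $e^{-\tau H'}\prod_{x\in R}P_x$ is a gate.*

*Proof.* First take exponentials of quadratic operators, following Ref. [12]. For the fermions with occupations $\nu$, hopping terms and $X_x,Y_x$ are Hermitian pairing terms. For nonzero variables the Gaussian trace formula reads

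$$
F^2=\Big(\prod u\Big)\det\Big(1+\prod_je^{Q_j}E_j\Big),\qquad E_j={\rm diag}(u_j,u_j^{-1}),
$$

where $Q_j$ is Hermitian and anticommutes with $\Gamma={\rm diag}(1,-1)$. Each $e^{Q_j}$ preserves the form $v^\dagger\Gamma v$, and each $E_j$ strictly decreases it for $v\ne0$. The product therefore has no eigenvalue $-1$. Since $F(0)>0$, Hurwitz's theorem also excludes zeros with vanishing coordinates.

Inserting $e^{-sD_x}$ adds a ferromagnetic Ising bond between two variables, which preserves the absence of zeros by Asano contraction [14]. Limits, and setting variables to 1, are covered by Hurwitz's theorem. This proves the first two claims.

Finally, $P_x=\lim_{s\to\infty}e^{-sD_x}$, and second-order perturbation theory on one bond gives

$$
e^{-\tau W_e}P_x=\lim_{s\to\infty}\exp\big[-\tau\big(sD_x+\sqrt{s/U}\,K_e\big)\big].
$$

The Trotter formula gives the last claim. ∎

Our last tool is Gaussian domination [9]. For $H_0=\sum_e(X_xX_y+Y_xY_y+Z_xZ_y)$ on an even torus, and any real bond field $h$,

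$$
\Psi_{H_0}\Big(\sum_eh_e(\sigma_x-\sigma_y)\Big)\le\frac12\sum_eh_e^2 .\tag{6}
$$

Let $E_0$ be the ground-state energy and $\Delta\ge0$ the lattice Laplacian. The limit $\beta\to\infty$ gives, for every real function $f$,

$$
H_0-E_0\ge f\cdot\Delta\sigma-\tfrac12f\cdot\Delta f.\tag{7}
$$

## 3. Results

**Theorem.** *There are positive constants $\delta_0,\theta_0,c,C$ such that, if*

$$
0<\delta\le\delta_0,\qquad U/t\ge C\delta^{-2},\qquad 0<T\le\theta_0t^2/U,\qquad L\ge C/\delta,
$$

*then an image of the Gibbs state of (1) satisfies*

$$
{\rm Prob}\,(|M|\ge0.08)\ge1-\exp(-c\,\delta^{-2/5}),\tag{8}
$$

*and $\langle M^2\rangle\ge0.006$. Both bounds persist as $T\to0$.*

The proof is a Peierls argument. A domain wall is either sharp, and costs exchange energy, or smooth, and costs anisotropy energy. We first derive the two inequalities that control these cases.

### 3.1. Exact inequalities: optimal detection axis and decoupling of distant fields

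**Proposition 1.** *For any $U>0$, $\beta>0$, real $t_\alpha$, and any mixed Hamiltonian without $Y$ fields, including (1),*

$$
\langle\sigma_x\sigma_y\rangle\ge|\langle X_xX_y\rangle|=|\langle Y_xY_y\rangle| .\tag{9}
$$

*Proof.* The case $x=y$ is an equality, so let $x\neq y$. The operators $P_x\pm X_x=2\lim_{s\to\infty}e^{-s\pm sX_x}$ are gates. On a singly occupied site, $1+\tau\sigma_x$ is proportional to $u^{\nu_{x\uparrow}+\nu_{x\downarrow}}$ with $u^2=(1-\tau)/(1+\tau)$. By Lemma 2, the function

$$
\big\langle(1+\tau\sigma_x)(P_x+X_x)(1+\tau\sigma_y)(P_y\pm X_y)\big\rangle,
$$

which is positive at $\tau=0$, has no zeros for $\tau>0$.

Use $\sigma_xX_x=i\varepsilon_xY_x$, particle–hole symmetry, and the rotation by $\pi$ about $Z$. The term linear in $\tau$ vanishes, and the coefficient of $\tau^2$ is $\langle\sigma_x\sigma_y\rangle\mp\varepsilon_x\varepsilon_y\langle Y_xY_y\rangle$. It must be nonnegative for both signs. ∎

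Summing (9) over $x,y$ and using the symmetry about $Z$, we see that no spin direction has a larger staggered structure factor than $Z$.

**Proposition 2.** *Let $H'$ be mixed, let $S,S'$ be disjoint sets of sites, and put*

$$
\Phi(a,b)=\Phi\Big(H'-a\sum_{x\in S}\sigma_x-b\sum_{x\in S'}\sigma_x\Big).
$$

*Then, for $a,b>0$,*

$$
ab\,|\partial_a\partial_b\Phi(a,b)|\le2\,[\Phi(a,b)-\Phi(-a,b)].\tag{10}
$$

Thus two fields act almost independently whenever it is cheap to reverse one of them.

*Proof.* Let $\mathcal Z(a,b)$ be the partition function. Let $\mathcal Z_m$ be its $m$-step Trotter approximant, with the two fields split off from $H'$. By Lemma 2 and Hurwitz's theorem, neither vanishes for ${\rm Re}\,a,{\rm Re}\,b>0$.

Fix such an $a$ and put $u=e^{-\beta b/m}$, $N=m|S'|$. Then

$$
\mathcal Z_m(\bar a,b)=A\,u^{-N}\prod_{j=1}^{2N}(1-\alpha_ju),\qquad|\alpha_j|\le1 .
$$

Particle–hole symmetry and Hermiticity give

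$$
\mathcal Z_m(-a,b)=\overline{\mathcal Z_m(\bar a,-\bar b)}=\bar A\,u^{-N}\prod_{j=1}^{2N}(u-\bar\alpha_j).
$$

Since $|u-\bar\alpha_j|\le|1-\alpha_ju|$ for $|u|<1$, the limit $m\to\infty$ yields

$$
|\mathcal Z(-a,b)|\le|\mathcal Z(\bar a,b)|,\qquad{\rm Re}\,a,{\rm Re}\,b>0.\tag{11}
$$

Now take $a,b>0$ and expand $\ln\mathcal Z(a+a\zeta,b+b\xi)=\sum c_{jk}\zeta^j\xi^k$ in the unit bidisc. For $|z|<1$, the function $\zeta\mapsto\ln|\mathcal Z(-a-a\zeta,b+bz\zeta)|$ is subharmonic. Average it over $|\zeta|=\rho$, apply (11), and let $\rho\to1$. This gives

$$
\ln\mathcal Z(-a,b)\le{\rm Re}\sum_{j\ge0}c_{jj}z^j .
$$

An analytic function $f$ on the unit disc with ${\rm Re}f\ge0$ obeys Carathéodory's bound $|f'(0)|\le2\,{\rm Re}f(0)$. Hence $|c_{11}|\le2[c_{00}-\ln\mathcal Z(-a,b)]$, which is (10). ∎

### 3.2. Sharp domain walls: comparison with the Heisenberg model

We use three length scales. *Cells* have side $r$, an absolute constant fixed below. *Blocks* have side $\ell$, the least multiple of $2r$ above $\kappa^{-2/5}$. *Cubes* have side $w$, the least multiple of $\ell$ above $\kappa^{-1/2}$. They form nested grids.

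The *box* of a cube is the concentric cube of side $3w$. We consider boxes only for cubes at distance at least $3w$ from the faces of $\Lambda$. Boxes are *separated* if their centers are at least $6w$ apart in the maximum norm. From now on $\kappa$ is small and $U^{-1/2}\le c\kappa$ with $c$ small, as the hypotheses of the Theorem allow.

**Lemma 3.** *Let $\varphi$ be a real field supported in $n$ separated boxes. Let $R$ be the set of sites within distance $w+1$ of these boxes, and let $H_0$ be the Heisenberg Hamiltonian on the periodic lattice $\Lambda$. Then*

$$
\Psi_{H_R}(\varphi\cdot\sigma)\le\Psi_{H_0}(\varphi\cdot\sigma)+Cnw\ln^2w.\tag{12}
$$

*Proof.* Set $\kappa=0$ in (2) on the bonds inside $R$, and call the resulting mixed Hamiltonian $H'$. This changes any response by at most $C\kappa|R|\le Cnw$.

Let $S$ and $S'$ consist of the sites at maximum-norm distance $1$ and $w$ from the boxes. Let $\vartheta_x$ equal $\pi$ on and inside $S$, vanish on and outside $S'$, and be linear in the distance in between.

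Suppose we rotate the spins of a state about a fixed axis by $\pm\vartheta_x$, or by $\pm\vartheta_x/2$. Only isotropic bonds are affected. The change of $\langle H'\rangle$ consists of a part odd in the sign and an even part bounded by

$$
\sum_e(\vartheta_x-\vartheta_y)^2\le Cnw .
$$

For one of the two signs, $\langle H'\rangle$ therefore increases by at most $Cnw$, while the entropy is unchanged. We use such trial states twice.

First, rotate the Gibbs state of $H'-\varphi\cdot\sigma$ about $X$ by $\pm\vartheta_x/2$. Put $V_Y=\sum\varphi_x\varepsilon_xY_x$. The responses to $\pm V_Y$ coincide by symmetry, so

$$
\Psi_{H'}(\varphi\cdot\sigma)\le\Psi_{H'}(V_Y)+Cnw.\tag{13}
$$

The gain is that $H'-V_Y$ is mixed for every sign pattern of $\varphi$.

Second, let $\Phi_j(a,b)$ be the function of Proposition 2 for $H'-jV_Y$, $j=0,1$. A rotation about $Y$ by $\pm\vartheta_x$ reverses the field on $S$. It leaves $V_Y$ and the field on $S'$ unchanged. Hence $\Phi_j(a,b)-\Phi_j(-a,b)\le Cnw$.

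Integrate (10) over $a,b\in[1/w,w]$. Since $|S|+|S'|\le Cnw^2$, replacing $1/w$ by $0$ costs at most $Cnw$. We obtain

$$
\Phi_j(0,0)=\Phi_j(w,0)+\Phi_j(0,w)-\Phi_j(w,w)+O(nw\ln^2w).\tag{14}
$$

Next, a field of strength $w$ on $S$ may be replaced by the constraint $\sigma=1$ on $S$, with an error at most $C|S|/w\le Cnw$ in $\Phi_j$. Compression to the constrained subspace lowers the partition function, which gives one direction. For the other, each bond touching $x\in S$ obeys

$$
X_xX_y+Y_xY_y\ge-\frac w6\cdot\frac{1-\sigma_x}2-\frac{24}w .
$$

After this replacement the spins on $S$ are conserved, and each reversed one costs at least $w-12$. Summing over them gives a factor at most $(1+e^{-\beta(w-12)})^{|S|}$. The same argument applies to $S'$.

A constrained shell disconnects its interior from its exterior. Therefore $\Phi_1-\Phi_0$ has the same value at $(w,0)$ and $(w,w)$, up to $Cnw$. At $(0,w)$ it equals, up to $Cnw$, the response $\Psi_*$ to $V_Y$ of the Heisenberg regions enclosed by the constrained shell $S'$. Equation (14) now gives

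$$
|\Psi_{H'}(V_Y)-\Psi_*|\le Cnw\ln^2w .
$$

The same derivation applies to $H_0$, with the same $\Psi_*$. Combine the two estimates with (13) and with $\Psi_{H_0}(V_Y)=\Psi_{H_0}(\varphi\cdot\sigma)$. ∎

Let $m_A$ denote the average of $\sigma$ over a set $A$. A *domino* $\Omega$ is a union of two blocks sharing a face. Let ${\rm Var}_\Omega$ be the mean of $(m_\omega-m_\Omega)^2$ over its cells $\omega$. Call $\Omega$ *rough* if ${\rm Var}_\Omega\ge10^{-3}$.

Call a box rough if it contains $k=\lceil c_0(w/\ell)^2\rceil$ disjoint rough dominoes. The geometric constant $c_0$ is fixed in Sec. 3.4.

**Lemma 4.** *For a suitable constant $r$, the probability that $n$ given separated boxes are all rough is at most $\exp(-cn\kappa^{-3/5})$.*

*Proof.* Fix $k$ disjoint dominoes in each box. Let $\Delta_*$ be the direct sum of their graph Laplacians with free boundaries. Suppose $\varphi$ is supported on the dominoes, has zero sum on each, and satisfies $|\varphi_x|\le v_0/2$.

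Use (3), (12), and (6) with $h=\nabla\Delta_*^{-1}\varphi$ inside the dominoes. Since $\Delta_*\le12$, the term $C\|\varphi\|^2$ from (3) can be absorbed, and

$$
\ln\langle e^{\varphi\cdot\sigma}\rangle\le C_1\,\varphi\cdot\Delta_*^{-1}\varphi+Cnw\ln^2w.\tag{15}
$$

Let $\Pi$ project onto functions on the dominoes that are constant on cells and have zero sum on each domino. With independent random signs $\zeta_\omega$, put

$$
\zeta=r^{-3/2}\sum_\omega\zeta_\omega1_\omega,\qquad\varphi=(\theta/\ell)\,\Pi\zeta .
$$

For large $\ell$ this field is small enough for (15). The bound $\cosh x\ge e^{x^2/3}$, valid for $|x|\le1$, gives

$$
\mathbb E_\zeta e^{\varphi\cdot\sigma}\ge\exp\big(\theta^2\|\Pi\sigma\|^2/3\ell^2\big).
$$

Put $G=C_1\theta^2\ell^{-2}\Pi\Delta_*^{-1}\Pi$. The $j$th nonzero Laplacian eigenvalue of a domino is at least $cj^{2/3}/\ell^2$. We may thus fix $\theta$, independently of $r$, so that $\|G\|\le1/4$. Since $\Pi$ has rank at most $2(\ell/r)^3$ per domino, the same eigenvalue bound gives ${\rm Tr}\,G\le C\theta^2nk\ell/r$.

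Gaussian linearization and $\cosh x\le e^{x^2/2}$ yield

$$
\mathbb E_\zeta e^{\zeta\cdot G\zeta}\le\det(1-2G)^{-1/2}\le e^{2{\rm Tr}\,G}.
$$

If all the dominoes are rough, then $\|\Pi\sigma\|^2\ge nk\ell^3/500$. Averaging (15) over $\zeta$ and using Markov's inequality, we bound the probability of this event by

$$
\exp\Big[-\theta^2nk\ell\Big(\frac1{1500}-\frac Cr\Big)+Cnw\ln^2w\Big].
$$

Fix $r$ so that $C/r\le1/3000$. There are at most $\exp[Cn(w/\ell)^3]$ choices of dominoes. The claim follows because $k\ell\asymp\kappa^{-3/5}$ dominates both $w\ln^2w\asymp\kappa^{-1/2}\ln^2\kappa$ and $(w/\ell)^3\asymp\kappa^{-3/10}$. ∎

### 3.3. Smooth domain walls: role of the hopping imbalance

For a block $B$, let $\Theta_B$ be the mean of $m_\omega^2$ over its cells. Call $B$ *weak* if $\Theta_B<0.02$. Let $H_{0,B}$ be the Heisenberg Hamiltonian of the bonds inside $B$, let $E_B$ be its lowest eigenvalue, and put

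$$
Q_B=\sum_{e\subset B}\big[\sigma_x\sigma_y+\tfrac12(X_xX_y+Y_xY_y)\big].
$$

We need the sum-rule bound of Kennedy, Lieb and Shastry [10] for arbitrary low-energy states, without rotational symmetry. A related estimate appears in Ref. [8]. We derive ours from weakly measured trial states, a device also used in Ref. [15].

**Lemma 5.** *For large $\ell$ there is $\alpha\in[2/3,1]$ such that, as operators on the spins of $B$,*

$$
\ell^3(0.03-\Theta_B)\le-\frac\alpha3Q_B+C_2(H_{0,B}-E_B).\tag{16}
$$

*Proof.* Close $B$ into a torus and take any state on it. Let $e_z$ and $e_\perp$ be the bond averages of $\langle\sigma_x\sigma_y\rangle$ and $-\frac12\langle X_xX_y+Y_xY_y\rangle$. Put $\eta=\langle H_0-E_0\rangle/\ell^3$. Comparison with the Néel state gives $e_z+2e_\perp\ge1-\eta/3$.

A bar denotes the average over momenta $\mathbf k$. Put $\gamma=\frac13\sum_i\cos k_i$ and $\mathcal S=\langle|\hat\sigma_{\mathbf k}|^2\rangle$. Then $\overline{\mathcal S}=1$, $e_z=\overline{\gamma\mathcal S}$, and $\Delta$ has symbol $6(1-\gamma)$.

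For a small $\lambda_0>0$, let $\psi=\gamma$ where $0<\gamma<1-\lambda_0$, and $\psi=0$ elsewhere. Let $\chi=\sqrt{(1+\gamma)/(1-\gamma)}$ on the support of $\psi$. The known value [10]

$$
\int\frac{d^3k}{(2\pi)^3}\,\max(\gamma,0)\sqrt{\frac{1+\gamma}{1-\gamma}}\approx0.35
$$

implies $I:=\overline{\psi\chi}\le0.36$ for large $\ell$.

By the Poincaré inequality on cells, a unit vector built from modes with $\gamma\ge1-\lambda_0$ is within $Cr\sqrt{\lambda_0}$ of its cell average. These modes therefore carry weight at most $\langle\Theta_B\rangle+Cr\sqrt{\lambda_0}$ in $\overline{\mathcal S}$. Hence

$$
e_z\le\langle\Theta_B\rangle+Cr\sqrt{\lambda_0}+\overline{\psi\mathcal S}.\tag{17}
$$

Define bounded nonnegative Fourier multipliers $p,q$, vanishing where $\psi$ does, by

$$
6(1+\gamma)p^2=\tfrac54\psi\chi,\qquad6(1-\gamma)pq=\psi .
$$

Then $3(1-\gamma)q^2=\frac25\psi\chi$.

Perform the measurement with Kraus operators proportional to $\exp(-\|\xi-\sqrt\epsilon\,p\sigma\|^2/4)$. Its outcome $\xi$ is $\sqrt\epsilon\,p\sigma$ plus standard Gaussian white noise. On average it preserves diagonal observables and multiplies matrix elements between $\sigma$ and $\sigma'$ by $\exp(-\epsilon\|p(\sigma-\sigma')\|^2/8)$.

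For an exchange of neighboring spins this factor is $\exp[-\epsilon\overline{(1+\gamma)p^2}]$. The mean excess energy per site after the measurement is thus

$$
\eta+\tfrac54\epsilon Ie_\perp+O(\epsilon^2).
$$

For each outcome apply (7) with $f=\sqrt\epsilon\,q\xi$. The mean of its right side per site is $\epsilon\overline{\psi\mathcal S}-\frac25\epsilon I+O(\epsilon^2)$. Both error constants depend only on $\lambda_0$. Therefore

$$
\overline{\psi\mathcal S}\le I\big(\tfrac25+\tfrac54e_\perp\big)+\eta/\epsilon+O(\epsilon).\tag{18}
$$

With $\alpha=(2+\frac54I)/3$ we have

$$
\begin{aligned}
e_z-I\big(\tfrac25+\tfrac54e_\perp\big)&=\frac{1-\frac54I}3(e_z+2e_\perp)-\tfrac25I+\alpha(e_z-e_\perp)\\
&\ge0.039-\eta+\alpha(e_z-e_\perp).
\end{aligned}
$$

Fix $\lambda_0$ and then $\epsilon$ small. Equations (17) and (18) give

$$
\langle\Theta_B\rangle\ge0.035+\alpha(e_z-e_\perp)-C_2\eta .
$$

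Removing the bonds that close the torus changes $e_z-e_\perp$ and $\eta$ by $O(1/\ell)$. This proves (16). ∎

**Lemma 6.** *There is a constant $\beta_0$ such that, for $\beta\ge\beta_0$, the probability that each of $n$ given separated boxes contains a weak block is at most $\exp(-cn\kappa^{-1/5})$.*

*Proof.* Fix one block in each box and let $R$ be their union. With $\lambda=2\kappa/\alpha$, define

$$
V=\lambda\ell^3\sum_B(0.025-\Theta_B),\qquad V'=\sum_B\Big[-\frac{2\kappa}3Q_B+\lambda C_2(H_{0,B}-E_B)\Big].
$$

By (16), $V\le V'-0.005\lambda n\ell^3$ on the Hilbert space of $H_R$.

Inside each block, $H_R-V'$ is isotropic with coupling $1+\kappa/3-\lambda C_2\ge1/2$. It is therefore mixed. This is the step that requires $\delta\ne0$. Proposition 1 gives $\langle Q_B\rangle\ge0$ in its Gibbs state.

Replace the state in one block by a ground state of $H_{0,B}$. This changes the boundary energy by at most $C\ell^2$ and lowers the entropy by at most $\ell^3\ln2$. Hence, in the same Gibbs state,

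$$
\langle H_{0,B}-E_B\rangle\le C(\ell^2+\ell^3/\beta).
$$

Convexity now gives $\Psi_{H_R}(V')\le C\lambda n\ell^3(\ell^{-1}+\beta^{-1})$. Thus $\Psi_{H_R}(V)\le0$ for $\beta\ge\beta_0$ and large $\ell$.

Since $v_x\le4\lambda$, Lemma 1 yields

$$
\ln\langle e^V\rangle\le Cn\ell^3(\lambda^2+U^{-1/2})\le0.001\lambda n\ell^3 .
$$

If all the blocks are weak, then $V\ge0.005\lambda n\ell^3$. This event therefore has probability at most $\exp(-0.004\lambda n\ell^3)$. Finally, $\lambda\ell^3\asymp\kappa^{-1/5}$, and there are only $(3w/\ell)^{3n}$ choices of blocks. ∎

### 3.4. Long-range order in single-shot images

*Proof of the Theorem.* Call a cube *bad* if its box is rough or contains a weak block, and *good* otherwise.

Any $j$ cubes include at least $j/216$ with separated boxes. If all are bad, at least half of those are bad for the same reason. Lemmas 4 and 6, summed over subsets, give

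$$
{\rm Prob}\,(j\text{ given cubes are bad})\le p_0^{\,j},\qquad p_0=\exp(-c\kappa^{-1/5}).\tag{19}
$$

Consider the box of a good cube. A domino $\Omega=B\cup B'$ in it that is not rough satisfies

$$
m_\Omega^2=\tfrac12(\Theta_B+\Theta_{B'})-{\rm Var}_\Omega\ge0.019,\qquad(m_B-m_\Omega)^2\le10^{-3},
$$

and likewise for $B'$. So $m_B$ and $m_{B'}$ have the same sign and modulus above $0.1$.

Label a block $+$ if $m_B>0.1$, $-$ if $m_B<-0.1$, and $0$ otherwise. Every domino not labeled $++$ or $--$ is rough. A domino overlaps at most ten others, so the box has fewer than $11k$ rough dominoes. In particular, it has at most $22k$ blocks labeled $0$.

The sets of $+$ blocks and of $-$ blocks each have edge boundary at most $11k$. By the isoperimetric inequality in a cube, each set or its complement has at most $Ck^{3/2}$ elements. We fix $c_0$ so small that one sign occupies all but a fraction $10^{-4}$ of the box. All 27 cubes in the box then have magnetization of that sign and modulus at least $0.09$. Neighboring good cubes therefore have the same sign.

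Suppose two cubes are not joined by a path of good cubes. Then either one of them is bad, or they are separated by a set of bad cubes that is connected when diagonal contacts are allowed [16]. Such a set of size $j$ must come within $j$ grid steps of one of the two cubes. By (19), the probability is at most

$$
\sum_{j\ge1}2(2j+1)^3(Cp_0)^j\le C'p_0,
$$

uniformly in $L$.

By Markov's inequality, with probability at least $1-10^3C'p_0$, a fraction $0.999$ of the cubes is joined to a fixed reference cube. For $L\ge C/\delta$, the omitted boundary layer contains at most a fraction $0.001$ of the sites. On this event

$$
|M|\ge0.998\cdot0.09-0.002>0.08 .
$$

Since $\kappa\asymp\delta^2$, this proves (8), and $\langle M^2\rangle\ge0.006$ follows for small $\delta_0$. The only restriction on temperature was $\beta\ge\beta_0$, in units of $U/(t_\uparrow t_\downarrow)$. ∎

By convexity, the bound on $\langle M^2\rangle$ also holds for the staggered magnetization of a single imaged plane, averaged over the choice of plane.

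The other two realizations compared in Ref. [3] cannot reach the reliability (8) at any temperature. The components of the staggered magnetization commute up to $O(L^{-3})$. Their limiting joint laws are therefore probability measures on the unit ball with the symmetry of the state.

For a fully balanced mixture, $M$ is then a radius times a uniform variable on $[-1,1]$. Asymptotically at least 8% of images have $|M|<0.08$. For an easy-plane readout of a $U(1)$-symmetric state, the fraction is at least $(2/\pi)\arcsin0.08>5\%$. With hopping imbalance it is at most $\exp(-c\delta^{-2/5})$.

## 4. Conclusions

We proved that weakly state-dependent tunneling gives long-range easy-axis AFM order in the three-dimensional half-filled Hubbard model at positive temperature. For each sufficiently large $U/t$, the result covers the whole window $C\sqrt{t/U}\le\delta\le\delta_0$. The temperature range, in units of $t^2/U$, does not shrink as $\delta\to0$. The mean-field prediction of Ref. [3] thus becomes a bound on the exact distribution of microscope images. The optimality of the easy axis, Eq. (9), holds without any restriction on the coupling.

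The constants in the Theorem have not been evaluated, so it does not certify the values $U=10t$, $\delta=0.05$ used in Ref. [3]. The proof uses particle–hole symmetry and therefore covers flat box traps but not harmonic confinement. Positive-temperature order in three dimensions at $\delta=0$, and at intermediate hopping ratios, is not settled here.
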